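\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\indicator}[1]{\mathbf{1}\!\left(#1\right)}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\vol}{vol}

\title{Stick to the Timetable! A Deterministic Sublogarithmic Algorithm for Maximal Matching in Low-Space MPC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a graph with $n$ vertices and $m$ edges that is spread over many machines, each able to store only $O(n^\delta)$ words, for an arbitrarily small constant $\delta>0$. In this low-space regime of Massively Parallel Computation (MPC), randomized algorithms have been known since 2018 to find a maximal matching in $\widetilde O(\sqrt{\log n})$ rounds. The best deterministic bound for general graphs has remained $O(\log n)$.

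We close this gap with a deterministic algorithm that finds a maximal matching in $O(\sqrt{\log n\,\log\log n})$ rounds. It uses $O(m+n)$ words of total space and polynomial local computation. The algorithm resembles protocols for low-energy radio networks, where a node is awake in only a few slots of a long schedule. Instead of random wake-up times, we use fixed timetables that work no matter which slots have already been used up.

We also consider the related problem of minimum-weight vertex cover, and approximate it deterministically, within any constant factor greater than $2$, in the same time and space.
\end{abstract}

\section{Introduction}

When a graph is too large for one computer, the dominant cost of processing it is often the number of times the machines must stop and exchange data. The MPC model~\cite{KSV} measures this cost. Its most restrictive standard version is the \emph{low-space} regime, in which a machine holds $O(n^\delta)$ words for a constant $\delta<1$. Here a machine may be unable to store even the neighbors of one vertex.

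Maximal matching is a basic benchmark for this regime. Simulating the classical parallel algorithms~\cite{II,Luby} takes $O(\log n)$ rounds. Ghaffari and Uitto~\cite{GU} reduced this to $O(\sqrt{\log n}\,\log\log n)$ using randomness. Czumaj, Davies and Parter~\cite{CDP} began the study of deterministic algorithms, and obtained $O(\log\Delta+\log\log n)$ rounds on graphs of maximum degree $\Delta$. Later work improved on this for sparse graphs~\cite{CDPstable,FGG}. As far as we know, however, it has remained open whether a uniform deterministic algorithm can use $o(\log n)$ rounds on all graphs, let alone match the randomized bound.

Our main result answers both questions.

\begin{theorem}\label{thm:main}
Fix $\delta\in(0,1)$, and let $G$ be any graph with $n$ vertices and $m$ edges. Then Algorithm~\ref{alg:main} deterministically finds a maximal matching of $G$ in
\[
O\big(\sqrt{\log n\,\log\log n}\big)
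\]
MPC rounds, using $O(n^\delta)$ words per machine and $O(m+n)$ words in total. All local computation takes polynomial time.
\end{theorem}

The total space is optimal, since the input must be stored. For $\Delta=n^{\Omega(1)}$, the round bound is even smaller than that of~\cite{GU}, by a factor $\sqrt{\log\log n}$. This small saving comes from reusing each gathered neighborhood several times, and is not specific to determinism. We do not claim that the round bound is optimal. It also does not improve with $\Delta$, so the algorithm of~\cite{CDP} is still the faster one when $\log\Delta=o(\sqrt{\log n\log\log n})$.

\subsection{Application: Weighted Vertex Cover}

The endpoints of a maximal matching form a $2$-approximate minimum vertex cover, so Theorem~\ref{thm:main} solves that problem too. If the vertices have different costs, a maximal matching no longer suffices. However, the central part of our algorithm can handle arbitrary vertex capacities. In Section~\ref{sec:cover} we use it to approximate weighted vertex cover within any constant factor greater than $2$, with the same time and space bounds. For comparison, directly simulating the deterministic distributed algorithm of~\cite{BCS} takes $O(\log\Delta/\log\log\Delta)$ rounds.

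\subsection{Techniques}

Our algorithm resembles, and in its rates loosely follows, the radio network algorithm of Dani, Gupta, Hayes and Pettie~\cite{DGHP}. There, a node cannot afford to hear from all its neighbors. Instead it wakes up in a few slots of a long schedule, at a rate tuned to the inverse of the residual degree. An edge is added when its endpoints complete a handshake without a collision, and the rate rises as the residual graph thins out. Thus each node deals with very few neighbors at a time, however large its degree.

This is just what a small machine needs. If every vertex deals with few neighbors, a machine can collect a ball of large radius and simulate many steps at once. The algorithm of~\cite{GU} obtains such a sparse graph by random sampling. The obstacle to derandomizing it is that the sample for each step must be good for the vertices that survived the previous step. So the known methods choose the samples one after another, and the speedup is lost.

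We avoid choosing samples at all. Each vertex gets about as many slots as it has edges, and each slot owns an equal share of the vertex's capacity. Each edge is awake in a few slots at either endpoint, according to a fixed timetable taken from an expander. This defines a graph of small degree on the slots. By expansion, \emph{whatever} capacity remains in the slots of a vertex, most of its edges see a representative share of it. Hence any nearly maximal fractional matching of the slots is also nearly maximal for the original graph.

The second difficulty is to round this fractional matching. Losing a constant factor would destroy the speedup, so we need a loss of $2^{-\Omega(A)}$ in $O(A)$ local steps, where $A$ is about $\sqrt{\log n}$. We first thin the support to small degree. We then run handshakes, raising the rates of the surviving edges after each step to compensate for the neighbors that were lost. Each step needs only $O(A)$ shared random bits, so we can try all seeds for many consecutive steps at once.

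\subsection{Related Work}

The randomized bound of~\cite{GU} is $O(\sqrt{\log\Delta}\,\log\log\Delta)$, plus a term that is at most $O(\log\log n)$. Onak~\cite{Onak} independently obtained $\widetilde O(\sqrt{\log n})$ rounds for approximate matching. With linear memory per machine, $O(\log\log n)$ randomized rounds suffice~\cite{BHH}. In low space there is a conditional lower bound of $\Omega(\log\log n)$ for component-stable algorithms~\cite{GKU,CDPstable}.

The deterministic algorithm of~\cite{CDP} uses $O(m+n^{1+\delta})$ total space. The same authors~\cite{CDPstable} improved its additive term to $O(\log\log\log n)$, and gave a much faster algorithm for $\Delta=2^{\log^{o(1)}n}$. They also gave a general derandomization, which is non-uniform and needs polynomially more machines. Fischer, Giliberti and Grunau~\cite{FGG} obtained $O(\log\lambda+\log\log n)$ rounds for arboricity $\lambda$, and $O(\log n)$ rounds for all graphs with linear total space. Deterministic sublogarithmic bounds are known for the different problem of $2$-ruling sets~\cite{GP}; see~\cite{CDMV} for a recent overview. The algorithms of~\cite{GU,CDP,FGG} also find maximal independent sets. Ours does not, and we leave that case open.

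Several of our ingredients have earlier sources. The slot graph is modeled on the replacement and zig-zag products~\cite{RVW}. Filling its capacities is a variant of the primal-dual step of Khuller, Vishkin and Young~\cite{KVY}. Our thinning procedure follows the staged sparsification of~\cite{CDP}. The rounding is a R\"odl nibble~\cite{Rodl}, and randomized nibbles of logarithmic length for regular graphs appear in~\cite{KPSW}. Within the nibble we use division by survival probabilities, as in online edge coloring~\cite{BSVW}, random vertex partitions~\cite{CLMMOS}, and local multicoloring~\cite{Kuhn}. Collecting balls by doubling is due to Lenzen and Wattenhofer~\cite{LW}.

\section{Preliminaries}

\subsection{Matchings}

A \emph{matching} is a set of pairwise disjoint edges. It is \emph{maximal} if no edge of the graph has two unmatched endpoints. For a nonnegative vector $x$ indexed by edges, the \emph{load} of a vertex $v$ is $x(v)=\sum_{e\ni v}x_e$. We call $x$ a \emph{fractional matching} if all loads are at most $1$. Given edge values $c_e\ge0$, we write $c\cdot x=\sum_e c_ex_e$ and $c(M)=\sum_{e\in M}c_e$.

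\subsection{Machines and Rounds}

The input is a simple graph on $\{1,\dots,n\}$, whose edges are distributed arbitrarily among $\Theta((m+n)/n^\delta)$ machines. Each machine has $O(n^\delta)$ words of $O(\log n)$ bits. In a round, each machine computes locally, and then sends and receives $O(n^\delta)$ words. At the end, each edge must be labeled as matched or unmatched. Logarithms are base $2$. We assume that $n$ exceeds a constant depending on $\delta$, as otherwise the graph fits on one machine.

Sorting and prefix sums take $O(1)$ deterministic rounds and linear total space~\cite{GSZ}. They allow us to compute degrees, to number the edges at each vertex, to add up values that share a key, and to deliver a record to everyone who requests it. We use these operations freely. We also need two standard tools.

\begin{proposition}[\cite{CPS,CDP}]\label{prop:seed}
Let $f(z)=\sum_i f_i(z)$, where $z$ is a seed of $O(\log n)$ bits, and machine $i$ can evaluate the $O(\log n)$-bit integer $f_i(z)$ in polynomial time. Then a seed with $f(z)\ge\Exp f$ can be found deterministically in $O(1)$ rounds, with polynomial local computation.
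\end{proposition}

\begin{proof}
Fix $\lfloor\frac\delta2\log n\rfloor$ bits at a time. For each setting of the next bits, machine $i$ sums $f_i$ over all completions. Add these vectors of sums along a tree of fan-in $n^{\delta/2}$, and keep the best setting.
\end{proof}

\begin{proposition}[Linial~\cite{Linial}; see also~\cite{FGG}]\label{prop:color}
Let $H$ have at most $n$ vertices and maximum degree at most $D$, where $2\le D=n^{o(1)}$. In $O(\log^*n)$ deterministic rounds, with $D^{O(1)}$ words per vertex, we can color $H$ with $D^{O(1)}$ colors so that distinct vertices within distance $2$ get different colors.
\end{proposition}

To generate $j$-wise independent uniform values, we evaluate a random polynomial of degree less than $j$ over a field of characteristic $2$, and discard any unwanted bits.

\subsection{Expanders}

For every perfect square $N$, the Margulis graph is an explicit $8$-regular multigraph on $N$ vertices. Its nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$; see~\cite{GG} and~\cite[Section 8]{HLW}. Since $(5\sqrt2/8)^6<1/2$, its $18A$-th power gives the following.

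\begin{proposition}\label{prop:expander}
For every perfect square $N$ and integer $A\ge1$, there is an undirected $2^{54A}$-regular multigraph $\Gamma_N$ on $\{1,\dots,N\}$ whose nontrivial normalized eigenvalues have absolute value at most $2^{-3A}$. The neighbors of a vertex can be listed in time $2^{O(A)}\polylog n$ when $N\le4n$.
\end{proposition}

\section{Notation}

\subsection{The residual graph}

The algorithm maintains a matching that only grows. The \emph{residual graph} consists of the edges with two unmatched endpoints; we discard isolated vertices. From now on, $m_0$ is the number of edges in the input. The symbols $m$ and $d(v)$ denote the number of edges and the degree of $v$ in the residual graph at the start of the current phase.

\subsection{Measuring time}

We use three units of time. A \emph{round} is a round of the MPC model. A \emph{step} is one update of a local process on a graph of small degree; many steps will be simulated in a single round. A \emph{phase} is one iteration of the main loop.

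Each phase has two integer parameters $1\le r\le A$. It shrinks the residual graph by a factor $2^{A/2}$, and it simulates $r$ steps at a time. We will always have $A=O(\sqrt{\log n\log\log n})$, so that $2^{O(A)}=n^{o(1)}$. Constants hidden in $O(A)$ and $O(rA)$ do not depend on $\delta$.

\subsection{Parameters}

Throughout, we set
\[
\ell=\lceil\log\log n\rceil,\qquad \omega=2^{-\lceil2\log n\rceil},\qquad J=\lceil16/\delta\rceil,\qquad\gamma=1/16.
\]
Within a phase, we set
\[
\eps=2^{-A},\qquad k=\eps^{-54},\qquad\eta=\eps^{22},\qquad D=k/\eta,\qquad B=\eps^{-3}.
\]
We require $A\ge A_0$, where the constant $A_0\ge10$ is chosen so that
\begin{equation}\label{eq:A0}
(226A+36J+9)\,2^{-A}\le2^{-A/2}\qquad\text{for all }A\ge A_0.
\end{equation}
An edge $uv$ is \emph{heavy} if $\max\{d(u),d(v)\}>D$, and \emph{light} otherwise. Finally, $Q=2^{O(A)}$ is a power of two that is at least $8D$, and at least the number of colors used by Proposition~\ref{prop:color} for degree $D$. We regard colors as elements of the field $\F_Q$, and fix an ordering of this field.

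\section{Maximal Matching Algorithm}

A phase treats the heavy edges first. Procedure FILL finds a fractional matching that nearly saturates an endpoint of almost every heavy edge. Procedure THIN moves it onto a subgraph of small degree, and repeated NIBBLE steps turn it into a matching that covers almost all of the saturated vertices, weighted by degree. The light edges already form a graph of small degree, so ordinary handshakes suffice for them.

A phase needs $2^{O(rA)}$ words per residual edge, and we pay for this with the space freed by earlier phases. Thus the algorithm starts slowly and accelerates. The constant $C$ in Algorithm~\ref{alg:main} comes from Lemma~\ref{lem:phase}.

\paragraph{Timetables.}
Give each vertex $v$ the \emph{slots} $(v,1),\dots,(v,N_v)$, where $N_v=\lceil\sqrt{d(v)}\rceil^2$. Note that $d(v)\le N_v\le4d(v)$. Number the edges at $v$ from $1$ to $d(v)$. If $e$ is the $i$-th of them, its \emph{timetable} $S(v,e)$ is the multiset of the $k$ slots $(v,j)$ with $j$ adjacent to $i$ in $\Gamma_{N_v}$.

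For a set $F$ of residual edges, the \emph{slot graph} has, for each $e=uv\in F$, one \emph{link} for each of the $k^2$ pairs in $S(u,e)\times S(v,e)$. A slot occurs at most $k$ times in timetables, so it meets at most $k^2$ links. There are at most $8m$ slots and $k^2m$ links.

\paragraph{Handshakes.}
Let $H$ be a graph of maximum degree at most $D$, with a coloring $\chi$ from Proposition~\ref{prop:color}. Label each edge $e=uv$ by $\chi(e)=\chi(u)+\chi(v)$. Adjacent edges get different labels. Let $p$ be a fractional matching of $H$ whose nonzero entries are at least $8/Q$.

We say that $e$ is \emph{awake} under the seed $(z_0,z_1)\in\F_Q^2$ if $z_0+z_1\chi(e)$ is among the first $\lceil p_eQ/8\rceil$ field elements. Its handshake \emph{succeeds} if it is awake and no adjacent edge is. Let $\Sigma_e(p)$ consist of the lexicographically first $\lfloor\gamma p_eQ^2\rfloor$ seeds under which the handshake succeeds. Lemma~\ref{lem:handshake} shows that there are enough of them. Discarding the other seeds gives us precise control of the probability that $e$ is matched.

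The pseudocode is given in Algorithms~\ref{alg:main}--\ref{alg:nibble}. We describe the seeds as random; the analysis explains how each one is chosen deterministically.

\begin{algorithm}[ht]
\caption{Main Algorithm: Deterministic maximal matching in low-space MPC.}\label{alg:main}
\begin{algorithmic}[1]
\While{the residual graph has $m>0$ edges}
  \State $a\gets\min\{\log(m_0/m),\ \frac\delta2\log n\}$
  \If{$a<C\ell$}
     \State $r\gets1$; \ $A\gets A_0$ \Comment{Warm-up}
  \Else
     \State $r\gets\lfloor\sqrt{a/(C\ell)}\rfloor$; \ $A\gets\ell r$
  \EndIf
  \State Do PHASE with parameters $A$ and $r$.
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{PHASE: Shrink the residual graph by a factor $2^{A/2}$.}\label{alg:phase}
\begin{algorithmic}[1]
\State $x\gets\mathrm{FILL}(F,w)$, where $F$ is the set of heavy edges and $w\equiv1$.
\State $U\gets\{v:x(v)\ge1-\eps\}$; \ $c_e\gets\sum_{v\in e\cap U}d(v)$ for $e\in F$.
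\State $p\gets\mathrm{THIN}(x,c)$. Let $H$ be the support of $p$, and color it.
\State Do $16A$ NIBBLE steps on $H$, starting from $p$.\label{line:nibble}
\State Let $H$ consist of the light edges with two unmatched endpoints, and color it.
\For{$64A$ steps}\label{line:light}
  \State For each edge $uv$ of $H$, set $p_{uv}\gets1/\max\{\deg_H(u),\deg_H(v)\}$.
  \State Draw $z\in\F_Q^2$, match every $e$ with $z\in\Sigma_e(p)$, and delete its endpoints from $H$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{FILL$(F,w)$: Use up the vertex capacities $w$ on the edges of $F$.}\label{alg:fill}
\begin{algorithmic}[1]
\State Build the slot graph. Give each slot $i$ of $v$ the capacity $w_i=w(v)/N_v$.
\State Give every link the weight $0$.
\For{$3A$ steps}
  \State For each slot $i$, let $\sigma_i=1-(\text{total weight of links at }i)/w_i$. \Comment{Unused share}
  \State For each slot $i$, let $R_i=\sum_{\text{links }ij}\sigma_j$. \Comment{Residual degree}
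  \State To each link $ij$ with $\sigma_i\sigma_j>0$, add $\sigma_i\sigma_j\min\{w_i/R_i,\,w_j/R_j\}$,
  \Statex \hspace{3em} rounded down to a multiple of $\omega$.
\EndFor
\State Return $x$, where $x_e$ is the total weight of the $k^2$ links of $e$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{THIN$(x,c)$: Make every entry of $x$ equal to $0$ or $\eta$.}\label{alg:thin}
\begin{algorithmic}[1]
\State $x\gets(1-2J\eps)x$; \ $\theta\gets\eps\omega$
\While{$\theta<\eta$}
  \State $\theta\gets\min\{\eta,\ 2^{\lfloor(\delta/4)\log n\rfloor}\theta\}$; \ $\beta\gets\theta/\eps^3$. Call $e$ \emph{small} if $0<x_e<\theta$.
  \State At each vertex, list the small edges. Put an edge in \emph{chunk} $j$ of that vertex
  \Statex \hspace{3em} if the entries of $x$ before it in the list sum to a value in $[j\beta,(j+1)\beta)$.
  \State Draw $3$-wise independent bits $Y_e$ with $\Exp Y_e=x_e/\theta$, for the small edges.
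  \State Call a chunk $K$ \emph{overfull} if $\theta\sum_{e\in K}Y_e>\sum_{e\in K}x_e+\eps\beta$.
  \State For small $e$, set $x_e\gets\theta Y_e$ if neither of its chunks is overfull, and $x_e\gets0$ otherwise.
\EndWhile
\State Return $x$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{NIBBLE: Turn a $\gamma$ fraction of $p$ into matching edges.}\label{alg:nibble}
\begin{algorithmic}[1]
\State Put each vertex $v$ in a bucket $h(v)$, one of $B$, by a $4$-wise independent hash of $\chi(v)$.
\State Call $v$ \emph{crowded} if $B\sum_{u:\,h(u)=h(v)}p_{uv}>1+\eps$.
\State Set $\hat p_{uv}\gets Bp_{uv}/(1+\eps)$ if $h(u)=h(v)$ and neither is crowded, and $\hat p_{uv}\gets0$ otherwise.
\State Independently of $h$, draw pairwise independent seeds $z_1,\dots,z_B\in\F_Q^2$.
\State Match every edge $e$ that lies inside a bucket $b$ and has $z_b\in\Sigma_e(\hat p)$.
\State Set $q(v)\gets\sum_{e\ni v}|\Sigma_e(\hat p)|/Q^2$ and $\xi(v)\gets\indicator{v\text{ was not matched in this step}}/(1-q(v))$.
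\State Call $v$ \emph{overloaded} if $\sum_up_{uv}\,\xi(u)>1+\eps$.
\State Set $p'_{uv}\gets0$ if $u$ or $v$ is overloaded. Otherwise set
\Statex \hspace{1.5em} $p'_{uv}\gets\frac{1-\gamma}{1+\eps}\,p_{uv}\,\xi(u)\xi(v)$, rounded down to a multiple of $1/Q^2$.
\State Replace $p$ by $p'$.
\end{algorithmic}
\end{algorithm}

\section{Maximal Matching Analysis}

We first show how to simulate steps quickly and without randomness. We then analyze the procedures in turn, and finally count the phases.

\begin{definition}
A \emph{local process} consists of $O(A)$ steps on a multigraph of maximum degree $2^{O(A)}$. Each vertex has a state of $2^{O(A)}$ words, and each step has a shared seed of $O(A)$ bits, possibly empty. The new state of a vertex is computed from the step number, the seed, and the old states within distance $O(1)$, using $2^{O(A)}$ words and polynomial time.

A \emph{score} assigns a number $\Phi_t$ to each configuration reachable in $t$ steps, such that the mean of $\Phi_{t+1}$ over the next seed is always at least $\Phi_t$. We require $\Phi_t$ to be a sum of one term per vertex, computed from its state with the same resources. The terms are rationals over a common denominator.
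\end{definition}

\begin{lemma}\label{lem:simulate}
Given a local process with a score, we can deterministically compute an execution whose final score is at least its initial score. This takes $O(\log r+A/r)$ rounds and $2^{O(rA)}$ words per vertex, provided this quantity is at most $n^{\delta/2}$.
\end{lemma}

\begin{proof}
The state of a vertex after $r$ more steps depends only on the seeds and on the states in a ball of radius $O(r)$. Such a ball has $2^{O(rA)}$ vertices. Every vertex learns its ball by doubling: if it knows its ball of radius $j$, it requests the radius-$j$ ball of each member. This takes $O(1+\log r)$ rounds and is done only once.

Now divide the steps into $O(A/r)$ blocks of at most $r$ steps. At the start of a block, each vertex requests the current states in its ball. For each of the $2^{O(rA)}$ seed sequences for the block, it computes its resulting state and its term of the score. We add up the terms for each sequence, and adopt a sequence with the largest sum. The mean of these sums is at least the score at the start of the block, so the score does not fall. Each block takes $O(1)$ rounds.
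\end{proof}

The next lemma is the heart of the algorithm. It is the only place where the timetables are used.

\begin{lemma}\label{lem:fill}
Suppose the capacities $w(v)$ are multiples of $\omega$ between $1$ and $n^{O(1)}$. Let $x=\mathrm{FILL}(F,w)$ and $s(v)=1-x(v)/w(v)$. Then every $x_e$ is a multiple of $\omega$, every $s(v)$ lies in $[0,1]$, and
\[
x_e\le\frac{k\,w(v)}{d(v)}\quad\text{for all }v\in e\in F,
\qquad\qquad
\sum_{uv\in F}s(u)s(v)\le6\eps^3m.
\]
Moreover, the loop in FILL is a local process with empty seeds.
\end{lemma}

\begin{proof}
One step adds at most $\sigma_i(w_i/R_i)\sum_{ij}\sigma_j=\sigma_iw_i$ to the links at slot $i$. So no capacity is exceeded, and every $\sigma_i$ stays in $[0,1]$. Since $s(v)$ is the average of $\sigma_i$ over the slots of $v$, it also lies in $[0,1]$. Every link of $e$ meets one of the at most $k$ slots in $S(v,e)$, whence $x_e\le kw(v)/N_v\le kw(v)/d(v)$. Each $\sigma_i$ is a rational of $O(\log n)$ bits, so a step can be carried out exactly in $2^{O(A)}$ words per slot.

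Let $\Psi=\sum_{\text{links }ij}\sigma_i\sigma_j$. We claim that, without the rounding, a step would at least halve $\Psi$. Assume $\Psi>0$. Assign each link with $\sigma_i\sigma_j>0$ to an endpoint that attains the minimum in its increment. Let
\[
f_i=\frac1{R_i}\sum_{ij\text{ assigned to }i}\sigma_j,
\]
with $f_i=0$ if $R_i=0$. The links assigned to $i$ gain weight $f_i\sigma_iw_i$, so the new value of $\sigma_i$ is at most $(1-f_i)\sigma_i$. In particular, the term of each link assigned to $i$ shrinks by at least the fraction $f_i$. Hence $\Psi$ drops by at least $\sum_i\sigma_iR_if_i^2$. Now
\[
\sum_i\sigma_iR_if_i=\Psi\qquad\text{and}\qquad\sum_i\sigma_iR_i=2\Psi,
\]
so the Cauchy--Schwarz inequality gives $\sum_i\sigma_iR_if_i^2\ge\Psi/2$. This proves the claim.

As $w_i\ge1/(4n)$, the rounding raises each $\sigma_i$ by at most $4nk^2\omega$. It therefore raises each term of $\Psi$ by at most $8nk^2\omega$, which is at most $\eps^3/2$ for large $n$. Thus a step takes $\psi=\Psi/(k^2m)$ to at most $\psi/2+\eps^3/2$. Initially $\psi\le1$, so after $3A$ steps $\psi\le2\eps^3$.

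It remains to pass from slots to vertices. Let $s(v,e)$ be the average of the final values $\sigma_i$ over the multiset $S(v,e)$. The links of $e=uv$ contribute exactly $k^2s(u,e)s(v,e)$ to $\Psi$, and so
\begin{equation}\label{eq:slots}
\sum_{e=uv\in F}s(u,e)\,s(v,e)\le2\eps^3m.
\end{equation}
Fix $v$. The numbers $s(v,e)$ are distinct coordinates of the vector obtained by applying the normalized adjacency matrix of $\Gamma_{N_v}$ to the vector of $\sigma$-values at $v$. That vector has mean $s(v)$ and entries in $[0,1]$. By Proposition~\ref{prop:expander}, $\sum_{e\ni v}(s(v,e)-s(v))^2\le\eps^6N_v$, and hence
\begin{equation}\label{eq:mix}
\sum_{e\ni v}|s(v,e)-s(v)|\le\eps^3\sqrt{d(v)N_v}\le2\eps^3d(v).
\end{equation}
This holds for every possible vector of $\sigma$-values, so it does not matter that the vector was produced using the timetables. Finally, for $e=uv$,
\[
s(u)s(v)\le s(u,e)s(v,e)+|s(u,e)-s(u)|+|s(v,e)-s(v)|.
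\]
Summing over $F$ and applying \eqref{eq:slots} and \eqref{eq:mix} gives the bound $2\eps^3m+4\eps^3m$.
\end{proof}

When $w\equiv1$ and $e$ is heavy, the lemma gives $x_e\le k/D=\eta$. Small entries are what make nearly lossless rounding possible. We begin that rounding by reducing the degree.

\begin{lemma}\label{lem:thin}
Let $x$ be a fractional matching whose entries are multiples of $\omega$ and at most $\eta$. Let the values $c_e$ be nonnegative integers of $O(\log n)$ bits. Then THIN can be run deterministically in $O(1)$ rounds and linear space, so that it returns a fractional matching $p$ with entries in $\{0,\eta\}$ and
\[
c\cdot p\ge(1-18J\eps)\,c\cdot x.
\]
\end{lemma}

\begin{proof}
Initially $\theta=\eps\omega\ge n^{-3}$. Every iteration but the last multiplies $\theta$ by at least $n^{\delta/4}/2$, so there are at most $J$ iterations. Between iterations, all entries are multiples of $\eps\omega$, and the nonzero ones lie in $[\theta,\eta]$. In particular, the final entries are $0$ or $\eta$. Since $\theta$ is always a power of two, the bits $Y_e$ can be generated exactly from a seed of $O(\log n)$ bits.

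The loads start at no more than $1-2J\eps$. Consider an iteration that starts with loads at most $1$. As $\beta\le1$, a vertex has at most $1/\beta+1\le2/\beta$ chunks. The total weight of a chunk grows by at most $\eps\beta$. So a load grows by at most $2\eps$, whatever the seed. By induction, the loads never exceed $1$.

A chunk $K$ has total weight at most $\beta+\theta\le2\beta$. Its entries are at least the previous value of $\theta$, so it has at most $2n^{\delta/4}/\eps^3\le n^{\delta/2}$ edges. We may therefore store each chunk on one machine.

Fix $e\in K$, and condition on $Y_e=1$. The other bits remain pairwise independent, so $\theta\sum_{e'\in K\setminus\{e\}}Y_{e'}$ has variance at most $2\theta\beta$. For $K$ to be overfull, this sum must exceed its mean by $\eps\beta-\theta\ge\eps\beta/2$. By Chebyshev's inequality,
\[
\Prob{K\text{ is overfull}\mid Y_e=1}\le\frac{8\theta}{\eps^2\beta}=8\eps.
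\]
Now consider the quantity
\[
f=\sum_{K}\ \sum_{e\in K}c_e\,\theta\,Y_e\left(\tfrac12-\indicator{K\text{ is overfull}}\right).
\]
Each small edge lies in exactly two chunks. Hence $f$ is at most the new total value of the small edges, while $\Exp f$ is at least $1-16\eps$ times their old total value. After multiplication by $2/\theta$, the sum $f$ has the form required by Proposition~\ref{prop:seed}. So we can find a seed that preserves a $1-16\eps$ fraction of $c\cdot x$. Over the whole procedure we retain a fraction at least $(1-2J\eps)(1-16\eps)^J\ge1-18J\eps$.
\end{proof}

The support of $p$ has maximum degree at most $1/\eta\le D$, so we can color it and use handshakes.

\begin{lemma}\label{lem:handshake}
Let $p$ be a fractional matching of $H$ whose nonzero entries are at least $8/Q$. Then the sets $\Sigma_e(p)$ are well defined, adjacent edges get disjoint sets, and
\[
(1-\eps)\gamma p_e\le|\Sigma_e(p)|/Q^2\le\gamma p_e.
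\]
\end{lemma}

\begin{proof}
Under a uniform seed, $e$ is awake with probability between $p_e/8$ and $p_e/4$. Adjacent edges have different labels, so their being awake are independent events. Given that $e=uv$ is awake, some adjacent edge is thus awake with probability at most $(p(u)+p(v))/4\le1/2$. Hence the handshake succeeds under at least $\gamma p_eQ^2$ seeds. Adjacent edges cannot succeed under the same seed. If $p_e>0$, then $\gamma p_eQ^2\ge Q/2\ge1/\eps$, so taking the floor loses at most an $\eps$ fraction.
\end{proof}

We next show that a NIBBLE step preserves almost all of the weight of each edge, in expectation. The buckets serve to make the fates of different neighbors of a vertex nearly independent, despite the short seed.

\begin{lemma}\label{lem:nibble}
Let $p$ be a fractional matching of $H$ whose nonzero entries lie in $[\eps^{38},\eps^6]$. For every seed, one NIBBLE step produces a matching $M$ in the support of $p$, and a fractional matching $p'$ that avoids the vertices of $M$. Each $p'_e$ is either $0$ or in $[p_e/2,\,2p_e]$. Furthermore, for every edge $e$,
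\[
\Prob{e\in M}\ge(1-7\eps)\,\gamma\,p_e
\qquad\text{and}\qquad
\Exp\,p'_e\ge(1-7\eps)(1-\gamma)\,p_e.
\]
\end{lemma}

\begin{proof}
By the definition of crowding, $\hat p$ is a fractional matching. Its nonzero entries are at least $\eps^{38}\ge8/Q$, so Lemma~\ref{lem:handshake} applies. Adjacent edges in its support lie in the same bucket and use the same seed. Therefore $M$ is a matching.

Given $h$, the probability that $v$ is matched is exactly $q(v)$, and $q(v)\le\gamma$. Consequently $\xi(v)$ has conditional mean $1$, is a function of $z_{h(v)}$ alone, and is either $0$ or in $[1,1/(1-\gamma)]$. A matched vertex has $\xi(v)=0$, and an overloaded vertex has $p'(v)=0$. For any other vertex,
\[
p'(v)\le\frac{(1-\gamma)\,\xi(v)}{1+\eps}\sum_up_{uv}\,\xi(u)\le1.
\]
Before rounding, a nonzero entry $p'_e$ lies between $\frac{15}{16(1+\eps)}p_e$ and $\frac{16}{15}p_e$. Rounding loses less than $1/Q^2$, which is at most an $\eps$ fraction. This proves the assertions that hold for every seed.

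For the first inequality, fix $e=uv$ and condition on $h(u)=h(v)$, an event of probability $1/B$. The vertex $v$ and its neighbors all have different colors. So the events $h(u')=h(v)$, for the neighbors $u'\ne u$ of $v$, are pairwise independent and have probability $1/B$. Their contribution to the sum that defines crowding has mean at most $1$ and variance at most $B\sum_{u'}p_{u'v}^2\le\eps^3$. The edge $e$ itself contributes at most $B\eps^6=\eps^3$. Thus $v$ is crowded with conditional probability at most $\eps^3/(\eps-\eps^3)^2\le2\eps$, and the same holds for $u$. It follows that
\[
\Prob{e\in M}\ge(1-\eps)\,\gamma\,\Exp\,\hat p_e\ge\frac{(1-\eps)(1-4\eps)}{1+\eps}\,\gamma p_e\ge(1-7\eps)\gamma p_e.
\]

For the second inequality, we first bound the probability of overloading. Fix $v$, and let $\mu_b=\sum_{u:\,h(u)=b}p_{uv}$. Given $h$, the sum $\sum_up_{uv}\xi(u)$ has mean at most $1$. It consists of one contribution from each bucket, and these are pairwise independent. The contribution of bucket $b$ lies in $[0,\frac{16}{15}\mu_b]$, so its variance is at most $\mu_b^2$. Applying Chebyshev's inequality and averaging over $h$,
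\[
\Prob{v\text{ is overloaded}}\le\frac1{\eps^2}\,\Exp\sum_b\mu_b^2\le\frac1{\eps^2}\left(\sum_up_{uv}^2+\frac1B\right)\le2\eps.
\]
Next, if $h(u)\ne h(v)$, then $\xi(u)$ and $\xi(v)$ are independent given $h$. Hence $\Exp[\xi(u)\xi(v)]\ge1-1/B$ for every edge $uv$. Since $\xi(u)\xi(v)\le(16/15)^2$, we obtain
\[
\Exp\big[\xi(u)\xi(v)\,\indicator{\text{neither is overloaded}}\big]\ge1-\eps^3-\left(\tfrac{16}{15}\right)^2\cdot4\eps\ge1-5\eps.
\]
Allowing for the rounding, $\Exp\,p'_e\ge\frac{(1-\eps)(1-5\eps)}{1+\eps}(1-\gamma)p_e\ge(1-7\eps)(1-\gamma)p_e$.
\end{proof}

Because these estimates are linear in $p$, they yield a score that lets us choose the seeds.

\begin{lemma}\label{lem:round}
Line~\ref{line:nibble} of Algorithm~\ref{alg:phase} is a local process, and Lemma~\ref{lem:simulate} computes an execution of it whose matching $M$ satisfies $c(M)\ge(1-113A\eps)\,c\cdot p$.
\end{lemma}

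\begin{proof}
Let $T=16A$. The nonzero entries start at $\eta=\eps^{22}$ and change by a factor of at most $2$ per step. So they stay in $[\eps^{38},\eps^6]$, and Lemma~\ref{lem:nibble} applies to every step. Each step looks only at distance $O(1)$. Its seed consists of four elements of $\F_Q$ for $h$, and four more for $z_1,\dots,z_B$, which is $O(A)$ bits in all.

Let $M_t$ be the set of edges matched in the first $t$ steps, and let $p_t$ be the fractional matching at that point. As $p_t$ avoids the vertices of $M_t$, each $M_t$ is a matching. Define
\[
\Phi_t=c(M_t)+\alpha_t\,c\cdot p_t,\qquad\text{where}\quad\alpha_t=(1-7\eps)^{T-t}\left(1-(1-\gamma)^{T-t}\right).
\]
The coefficients have $O(A^2)$ bits, and satisfy $(1-7\eps)(\gamma+(1-\gamma)\alpha_{t+1})\ge\alpha_t$. By Lemma~\ref{lem:nibble}, the mean of $\Phi_{t+1}$ is therefore at least $\Phi_t$. Splitting the contribution of each edge between its endpoints makes $\Phi_t$ a score. Since $\alpha_T=0$ and $(1-\gamma)^T\le\eps$, we conclude that
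\[
c(M_T)=\Phi_T\ge\Phi_0\ge(1-7T\eps-\eps)\,c\cdot p\ge(1-113A\eps)\,c\cdot p.\qedhere
\]
\end{proof}

We can now account for an entire phase.

\begin{lemma}\label{lem:phase}
There is an absolute constant $C\ge1$ such that the following holds whenever $2^{CrA}\le n^{\delta/2}$. PHASE can be run deterministically in $O(\log r+A/r+\log^*n)$ rounds and $O(2^{CrA}m+n)$ total space, and it leaves at most $2^{-A/2}m$ residual edges.
\end{lemma}

\begin{proof}
We divide the edges into three classes.

First, consider the heavy edges with no endpoint in $U$. Each has $s(u)s(v)>\eps^2$, so by Lemma~\ref{lem:fill} there are at most $6\eps m$ of them.

Second, consider the heavy edges with an endpoint in $U$. Let $\vol(U)=\sum_{v\in U}d(v)\le2m$. By the choice of the values $c_e$,
\[
c\cdot x=\sum_{v\in U}d(v)\,x(v)\ge(1-\eps)\vol(U).
\]
By Lemmas~\ref{lem:thin} and~\ref{lem:round}, the matching $M$ found in line~\ref{line:nibble} has
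\[
c(M)\ge\big(1-(113A+18J+1)\eps\big)\vol(U).
\]
But $c(M)$ is exactly the sum of the degrees of the matched vertices of $U$. So at most $(226A+36J+2)\eps m$ edges of this class survive.

Third, consider the light edges, which form a graph of maximum degree at most $D$. In each step of the loop at line~\ref{line:light}, $p$ is a fractional matching with entries at least $1/D\ge8/Q$. By Lemma~\ref{lem:handshake}, the selected edges form a matching, and $e$ is selected with probability at least $p_e/32$. The number of edges deleted is at least half the sum of the degrees of the newly matched vertices. If $m_t$ edges remain after $t$ steps, the next step therefore deletes, in expectation, at least
\[
\frac12\sum_{uv}\frac{p_{uv}}{32}\big(\deg_H(u)+\deg_H(v)\big)\ge\frac{m_t}{64}
\]
of them. Thus $\Phi_t=-(63/64)^{64A-t}m_t$ is a score for this local process. Lemma~\ref{lem:simulate} gives an execution that leaves at most $(63/64)^{64A}m\le\eps m$ light edges.

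Altogether, at most $(226A+36J+9)\eps m$ edges survive, which is at most $2^{-A/2}m$ by~\eqref{eq:A0}.

As for the cost, the slot graph is built in $O(1)$ rounds and $O(k^2m)$ space, by numbering the edges at each vertex and applying Proposition~\ref{prop:expander}. We invoke Lemma~\ref{lem:simulate} three times, always on $O(m)$ vertices; for FILL we use the score $0$. We invoke Proposition~\ref{prop:color} twice and Lemma~\ref{lem:thin} once. Everything else is sorting and summation. We choose $C$ so that $2^{CrA}$ bounds the space per vertex or edge in each of these operations.
\end{proof}

All that is left is to check that the main loop stays within its space budget, and to count its phases.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each phase matches only previously unmatched vertices, and the algorithm stops only when the residual graph is empty. So its output is a maximal matching.

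In a warm-up phase, $2^{CrA}=2^{CA_0}$ is a constant. In any other phase, $CrA=C\ell r^2\le a$, so
\[
2^{CrA}\le\min\{m_0/m,\ n^{\delta/2}\},
\]
and $A_0\le\ell\le A=O(\sqrt{\ell\log n})$. In both cases Lemma~\ref{lem:phase} applies, and the total space is $O(m_0+n)$.

Let $b=\log(m_0/m)$. While edges remain, $b\le2\log n$, and hence $a\ge\delta b/4$. Every phase increases $b$ by at least $A/2$. There are thus $O(\ell)$ warm-up phases, each taking $O(\log^*n)$ rounds.

In each later phase we have $b\ge C\ell$, and $b$ increases by at least
\[
\frac{\ell r}2\ge\frac14\sqrt{\frac{a\ell}{C}}=\Omega\big(\sqrt{b\ell}\big).
\]
It follows that $\sqrt b$ increases by $\Omega(\sqrt\ell)$, so there are $O(\sqrt{(\log n)/\ell})$ such phases. Each takes $O(\log r+A/r+\log^*n)=O(\ell)$ rounds. The total number of rounds is
\[
O\left(\ell\log^*n+\ell\sqrt{(\log n)/\ell}\right)=O\big(\sqrt{\log n\,\log\log n}\big).
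\]
All local computations are polynomial, since every set of seeds that we enumerate has polynomial size.
\end{proof}

\section{Weighted Vertex Covers}\label{sec:cover}

We stated Lemma~\ref{lem:fill} for general capacities because it is useful by itself. For vertex cover, a fractional solution serves as a certificate, so no rounding is needed.

\begin{definition}
A \emph{vertex cover} is a set of vertices that meets every edge. Given vertex costs $W(v)$, we write $\mathrm{OPT}$ for the least total cost of a vertex cover.
\end{definition}

\begin{theorem}\label{thm:cover}
Fix $\delta,\kappa\in(0,1)$, and let $G$ have positive integer vertex costs bounded by $n^{O(1)}$. A vertex cover of cost at most $\frac{2}{1-\kappa}\mathrm{OPT}$ can be found deterministically in $O(\sqrt{\log n\,\log\log n})$ rounds, using $O(n^\delta)$ words per machine and space linear in the size of the graph.
\end{theorem}

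\begin{proof}
Multiply the costs by $\lceil1/\kappa\rceil$, so that $\kappa W(v)\ge1$ for all $v$. We maintain a nonnegative edge vector $y$, initially zero, with $y(v)\le W(v)$ for all $v$. The current cover consists of the vertices with $W(v)-y(v)\le\kappa W(v)$. The residual graph now consists of the edges that it does not cover.

Run Algorithm~\ref{alg:main}, replacing PHASE by the following. Let $F$ be the set of all residual edges, let $w(v)=W(v)-y(v)$, and add $\mathrm{FILL}(F,w)$ to $y$. Every residual vertex has $w(v)>\kappa W(v)\ge1$, and $w(v)$ is a multiple of $\omega$. So Lemma~\ref{lem:fill} applies, and the constraints on $y$ are preserved.

If $v$ is still outside the cover after the phase, then $s(v)w(v)>\kappa W(v)\ge\kappa w(v)$, so $s(v)>\kappa$. Hence at most $6\eps^3m/\kappa^2$ edges remain uncovered. This is at most $2^{-A/2}m$, once $A_0$ is large enough in terms of $\kappa$. The bounds on rounds and space now follow as in the proof of Theorem~\ref{thm:main}.

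Finally, summing $y(v)\le W(v)$ over an optimal cover shows that $\sum_ey_e\le\mathrm{OPT}$. Every vertex in our cover has $W(v)\le y(v)/(1-\kappa)$. Its total cost is therefore at most $\frac2{1-\kappa}\sum_ey_e\le\frac2{1-\kappa}\mathrm{OPT}$.
\end{proof}

\end{document}
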